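\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\co}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\oW}{\overline{\mathcal W}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tA}{\widetilde A}
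\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Igs}{Igs}

\begin{document}
\title{$p$-adic Hodge parameters and invariant norms for $\GL_3(\Q_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an absolutely irreducible $3$-dimensional de Rham representation of the Galois group of $\Q_p$, occurring in the cohomology of a unitary Shimura surface, is determined by the norm that integral cohomology induces on the associated locally algebraic representation of $\GL_3(\Q_p)$. The Galois representation is recovered from the unit ball by an explicit local functor. In particular, different Hodge parameters give inequivalent norms.
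\end{abstract}
\tableofcontents

\section{Introduction}

To a de Rham representation $\rho$ of $\Gal_{\Q_p}$ with distinct Hodge-Tate weights one attaches a locally algebraic representation of $\GL_n(\Q_p)$, which forgets the Hodge filtration. The $p$-adic Langlands program started from Breuil's idea \cite{Br04} that the filtration should reappear as an invariant norm on this representation (see \cite{ST06}, \cite{BS07} for general $n$). When $\rho$ is automorphic, the norm should be the one given by integral cohomology. For $n=2$ this is a theorem (\cite{BB10}, \cite{Col10}, \cite{Em11}).

For $n=3$, Ding \cite{Di24} found the Hodge parameter of a non-critical crystalline representation in a different place: an extension, involving a second copy of the locally algebraic representation, inside the locally analytic vectors of a Hecke eigenspace. The method has been extended to $\GL_n$ in \cite{Di25}, and to some non-crystalline cases in \cite{He26a}, \cite{He26b} (see also \cite{BD20}). These results use non-classical $p$-adic eigenforms, which are not shown to be limits of classical ones. So they leave the original question about the norm open. We prove that for $\GL_3(\Q_p)$ the norm does determine $\rho$, whatever the type of $\rho$.

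Let $F/F^+$ be a CM extension with $F^+\neq\Q$ in which $p$ splits completely. Consider the Shimura surfaces of a unitary group over $F^+$ with signature $(2,1)$ at one real place and definite at the others. Let $v,\bar v$ be conjugate places of $F$ above $p$. Let $\tH$ be the completed cohomology in degree $2$, with infinite level at $v\bar v$ and coefficients in a finite extension $E$ of $\Q_p$, localized at a maximal ideal $\fm$ of the Hecke algebra. We always assume the standard Hypothesis \ref{Hglob} on $\fm$. Then $\tH$ is a unitary Banach representation of $G:=\GL_3(\Q_p)$, with unit ball $\tH^0$. A system $\fp$ of Hecke eigenvalues in $E$ gives a $3$-dimensional representation $r$ of $\Gal_F$, and we put $\rho:=r|_{\Gal_{F_v}}$.

On the local side, let $\Pi^0$ be any $\co_E[G]$-module whose reductions modulo powers of $p$ are smooth. In \S\ref{S2} we attach to it representations $\bV(\Pi^0/p^s)$ of $\Gal_{\Q_p}$, for $s\geq1$. Let $\fa(\Pi^0)\subset E[\Gal_{\Q_p}]$ be the ideal spanned by the elements of $\co_E[\Gal_{\Q_p}]$ that kill all of them.

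\begin{theorem}\label{Tmain}
Assume that $\rho$ is absolutely irreducible and that $r$ has distinct Hodge-Tate weights at $v$ and $\bar v$. Let $\Pi=\pi\otimes_EL\subset\tH[\fp]$ be an irreducible locally algebraic subrepresentation, with $\pi$ smooth and generic and $L$ algebraic. Put $\Pi^0:=\Pi\cap\tH^0$.

(1) (Reconstruction) We have
\[
\fa(\Pi^0)=\Ker\big(E[\Gal_{\Q_p}]\lra\End_E(\rho)\big).
\]
Hence $\rho$ is determined by $\Pi$ together with the equivalence class of its norm.

(2) (Comparison) Let $(\tH',\fp',\rho')$ be a second datum satisfying the same assumptions, possibly for another CM field. If there is a non-zero continuous $G$-equivariant map $\Pi\to\tH'[\fp']$, then $\rho\cong\rho'$.
\end{theorem}

The non-critical crystalline representations $V(\underline\alpha,h,a)$ of \cite{Di24}, with fixed Frobenius eigenvalues $\underline\alpha$ and weights $h$, are distinguished by the Hodge parameter $a$. They all have the same locally algebraic representation, and part (2) gives:

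\begin{corollary}
Suppose that $V(\underline\alpha,h,a)$ and $V(\underline\alpha,h,a')$ both occur as in Theorem \ref{Tmain}, with $a\neq a'$. Then neither of the two resulting norms on their common locally algebraic representation is bounded by a multiple of the other.
\end{corollary}

\begin{remark}
(1) Only classical cohomology enters the statement. If $L$ is trivial, $\Pi^0$ is the set of classes in $\pi$ that are integral at some finite level. There is no condition on the slopes, the refinements or the Weil-Deligne representation. For instance, $\pi$ may be Steinberg or supercuspidal.

(2) Some irreducibility assumption is needed. In the ordinary case the closure of $\Pi$ comes from a continuous principal series, which does not depend on $a$.

(3) Scholze's functor \cite{Sch18} also produces Galois representations from representations of $\GL_n$. In \cite{Liu21} it is applied to the whole localized space of automorphic forms and, under a flatness hypothesis, to mod $p$ eigenspaces. Here we need a functor that preserves injections and is non-zero on the classical vectors alone.

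(4) We do not prove the converse, that the norm depends only on $\rho$. This is a form of the locality question discussed in \cite{BHH26}. Nor do we treat $n\geq4$: the description of the boundary terms in \S\ref{S3.3} is special to $n=3$.
\end{remark}

We now describe the functor and the proof. Let $C$ be the tilt of $\bC_p$, let $\zeta\in C$ be a compatible system of $p$-power roots of unity, and put $B:=W_s(C)/W_s(\co_C)$. Let $U\cong\Q_p^2$ be the unipotent subgroup of $G$ given by the first row. It has the character $\chi(a,b)=[\zeta^a]$. For a smooth representation $\tau$ of $G$ killed by $p^s$, put
\[
\cW(\tau):=\varinjlim_{U'}\,(\tau\otimes B)^{U'=\chi},
\]
where $U'$ runs over the compact open subgroups of $U$ and the transition maps are traces. Let $\oW(\tau)$ be the quotient by the \emph{thin} vectors, those whose translates under the remaining simple root subgroup span a module of slow growth. It has semilinear actions of $\varphi$ and $\Gal_{\Q_p}$, and $\bV(\tau):=\Hom_\varphi(B,\oW(\tau))$. The main step is the following statement, which involves no Hecke eigenvalue.

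\begin{theorem}[see Theorem \ref{Tdesc}]\label{Tintro}
Let $H:=\tH^0/p^s$. Then $\oW(H)=\bV(H)\otimes B$. Every relation satisfied by the Hecke operators and the geometric action of $\Gal_{F_v}$ on $H$ also holds on $\bV(H)$, for the Galois action defined from the action of $G$.
\end{theorem}

To prove it, we take a perfectoid ring $R$ with two maps $x,y:C\to R$. We use $x$ to base change the Shimura surface, and $y$ to define the character $\chi$. Over the open cell of the flag variety, the theory of Igusa stacks identifies the quotient of the surface by $U$ with a space of extensions $0\to\co(-1)\to\cE\to\co^2\to0$ on the Fargues-Fontaine curve. This space does not depend on $x$. The sheaf on it defined by $\chi$ depends only on the sum of the divisors of $x$ and $y$. So $x$ and $y$ can be exchanged, and this exchanges the geometric Galois action with the one built into $\cW$. When the two divisors are disjoint, the complement of the open cell contributes only thin vectors. To deal with $\varphi$ one has to move $y$ across $x$, which we do by a removable singularity argument. Finally, holomorphic forms restricted to the Igusa tower at the \emph{other} place $\bar v$ show that classical vectors survive in $\oW$.

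Several ideas are borrowed. The use of traces over unipotent subgroups follows Breuil's generalization \cite{Br15} of Colmez's functor, and the module $B$ comes from Colmez's Kirillov model \cite{Col10}. That Whittaker coefficients live on symmetric powers of the curve goes back to Drinfeld \cite{Dr83}. Fourier coefficients on Igusa varieties are as in Howe's work \cite{Ho20}, \cite{Ho25}. The removal of singularities is in the spirit of Scholze's Hebbarkeitssatz \cite{Sch15}.

\section{A functor to Galois representations}\label{S2}

\subsection{Preliminaries and notation}
Let $C$ and $\zeta=(1,\zeta_p,\dots)$ be as above, $k:=\overline{\F}_p\subset\co_C$ and $\varpi:=\zeta-1$. Normalize the valuation by $\val(\varpi)=1$, so that $\val(\zeta^a-1)=|a|_p^{-1}$ for $a\in\Q_p^\times$. The group $\Omega:=\Gal_{\Q_p}\times\varphi^{\Z}$ acts on $C$. Define $\nu:\Omega\to\Q_p^\times$ by $\gamma(\zeta)=\zeta^{\nu(\gamma)}$.

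Fix $s\geq1$ and put $\Lambda:=\Z/p^s$. Tensor products of $\Lambda$-modules are over $\Lambda$ unless indicated. Put
\[
A:=W_s(\co_C),\qquad\tA:=W_s(C),\qquad B:=\tA/A.
\]
The module $B$ is faithfully flat over $\Lambda$ and over $W_s(k)$. For $A$-modules, ``torsion'' and ``divisible'' refer to powers of $[\varpi]$, and ``almost'' refers to the ideal generated by the $[\varpi^{1/p^j}]$.

\begin{lemma}\label{Lphi}
Let $M$ be a $\Lambda$-module. Every $A$-submodule of $M\otimes B$ stable under $\varphi^{\pm1}$ has the form $M'\otimes B$ with $M'\subset M$. Moreover $\Hom_{A,\varphi}(B,M\otimes B)=M$.
\end{lemma}
\begin{proof}
For the first claim, after dividing by the largest $M'\otimes B$ contained in the submodule, it suffices to show that a non-zero stable submodule contains $m\otimes B$ for some $m\neq0$. Such a submodule meets $M_0\otimes_{\F_p}C/\co_C$ non-trivially for some finite $M_0\subset M[p]$. Let $P\subset M_0\otimes_{\F_p}C$ be the preimage of the intersection. It is $\varphi$-stable and strictly contains $M_0\otimes\co_C$, so it is unbounded. All norms on a finite dimensional $C$-vector space are equivalent, so the gauge seminorm of $P$ has a non-zero kernel. This kernel is a $\varphi$-stable $C$-subspace contained in $P$, and is therefore spanned by elements of $M_0$. The second claim follows by applying the first to the graph of a homomorphism.
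\end{proof}

\begin{lemma}\label{Lcap}
For $a_0\in\Z_p$ and $d\geq1$, we have $\val\prod_{a=0}^{p^d-1}(\zeta^{a_0}-\zeta^a)\geq dp^d/2$.
\end{lemma}
\begin{proof}
For each $0\leq i<d$, there are $(p-1)p^{d-i-1}$ factors of valuation $p^i$.
\end{proof}

\subsection{Thin vectors}
Consider the following elements of $G$:
\[
u(a,b)=\begin{pmatrix}1&a&b\\0&1&0\\0&0&1\end{pmatrix},\quad
n(c)=\begin{pmatrix}1&0&0\\0&1&c\\0&0&1\end{pmatrix},\quad
t(z)=\begin{pmatrix}z&0&0\\0&1&0\\0&0&1\end{pmatrix}.
\]
Put $U:=u(\Q_p,\Q_p)$, $U_j:=u(p^{-j}\Z_p,p^{-j}\Z_p)$, $U_{13}:=u(0,\Q_p)$ and $N:=n(\Q_p)$.

Let $M$ be an $A[N]$-module. We call $m\in M$ \emph{thin} if for every $\delta>0$ in $\Z[1/p]$ there are monic polynomials $P_j\in A[Y]$ such that
\[
P_j(n(p^{-j}))[\varpi^\delta]m=0\quad\text{for all }j,\qquad\lim_{j\to\infty}p^{-j}\deg P_j=0.
\]
The thin vectors form a submodule, and the quotient has no non-zero almost zero element. Homomorphisms preserve thin vectors. A vector of a submodule is thin there if and only if it is thin in $M$.

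\begin{lemma}\label{Lthin}
(1) Let $M$ be a torsion $A[N]$-module. Suppose that $M$ is the module of compactly supported sections of a sheaf on $\Q_p$, and that $n(c)$ acts on the stalk at $m$ by $[\zeta^{cm}]$. Then every vector of $M$ is thin.

(2) Let $M$ be a smooth representation of $N$ over $W_s(k)$. Then every thin vector of $M\otimes_{W_s(k)}B$ is fixed by $N$.
\end{lemma}
\begin{proof}
(1) Take a section supported in $p^{-e}\Z_p$ and killed by $[\varpi]^l$. Let $d$ be the least integer with $dp^d\geq2lp^{e+j}$. Then $p^d=o(p^j)$. Put $Q=\prod_{a=0}^{p^d-1}(Y-[\zeta^{a/p^{e+j}}])$. By Lemma \ref{Lcap}, $Q(n(p^{-j}))$ acts on each stalk over $p^{-e}\Z_p$ by an element of $(p,[\varpi]^l)$. So we can take $P_j=Q^s$.

(2) As $N$ is $p$-divisible, $(M/M^N)^N=0$. So we may assume $M^N=0$, and we must show that there is no non-zero thin vector. If there is one, there is one killed by $p$. Since $k$ is the residue field of $C$, we can write it as $\sum m_i\otimes a_i\in M[p]\otimes_kC/\co_C$, with $m_i\neq0$ and $|a_1|>|a_2|>\dots>1$. After multiplying by an element of $\co_C$ it becomes $m\otimes a$, with $m\neq0$ and $|a|>1$. Choose $\delta$ with $|\varpi^\delta a|>1$. Then the reduction of $P_j$ to $k[Y]$, evaluated at $n(p^{-j})$, kills $m$. As $n(p^{-j})$ acts unipotently on $m$, so does $(n(p^{-j})-1)^{\deg P_j}$. For fixed $i$ and large $j$ we get
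\[
(n(p^{-i})-1)m=(n(p^{-j})-1)^{p^{j-i}}m=0.
\]
Thus $m\in M^N$, a contradiction.
\end{proof}

\subsection{The functor $\bV$}\label{S2.3}
For a smooth representation $M$ of a $\Q_p$-vector group such as $U$, put $H^i_c(U,M):=\varinjlim_{U'}H^i(U',M)$. Here $U'$ runs over the compact open subgroups and the transition maps are corestrictions. Let $\chi(u(a,b)):=[\zeta^a]$. For a smooth representation $\tau$ of $G$ over $\co_E/p^s$, put
\[
\cW(\tau):=H^0_c\big(U,\tau\otimes B(\chi^{-1})\big).
\]
The group $N$ normalizes $U$ and fixes $\chi$, so it acts on $\cW(\tau)$. An element $\gamma\in\Omega$ acts semilinearly by $t(\nu(\gamma))\otimes\gamma$. This action commutes with $N$, and so preserves thin vectors. Let $\oW(\tau)$ be the quotient of $\cW(\tau)$ by its thin vectors, and put
\[
\bV(\tau):=\Hom_{A,\varphi}(B,\oW(\tau)).
\]
This is an $\co_E[\Gal_{\Q_p}]$-module. The functors $\cW$, $\oW$ and $\bV$ are $\co_E$-linear and preserve injections.

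The ideal $\fa(\Pi^0)$ of the introduction is now defined. Two commensurable lattices map to each other, with composites equal to a fixed power of $p$. Hence they have the same ideal $\fa$.

\section{Shimura surfaces over two untilts}\label{S3}

\subsection{The global setting}\label{S3.1}
Let $F/F^+$ be as in the introduction, and consider the unitary group of a $3$-dimensional hermitian space with the signatures given there. Fix a $p$-adic place of $F^+$, an identification of the group at this place with $G$, and a sufficiently small level away from it. For $K\subset G$ compact open, let $X_K$ be the Shimura surface. It is projective and defined over $F$. Its cohomology always means geometric \'etale cohomology.

Let $\fm$ be a maximal ideal of the abstract unramified Hecke algebra over $\co_E$. Put
\[
H=H_s:=\varinjlim_KH^2(X_K,\co_E/p^s)_\fm,\qquad\tH^0:=\varprojlim_sH_s,\qquad\tH:=\tH^0[1/p].
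\]
Let $\bT$ be the completed Hecke algebra acting on $\tH^0$.

\begin{hypothesis}\label{Hglob}
(1) $H^i(X_K,\co_E/p)_\fm=0$ for all $K$ and all $i\neq2$.

(2) There is a representation $r_\bT$ of $\Gal_F$ on a free $\bT$-module of rank $3$ such that each $H^2(X_K,\co_E)_\fm$ is the tensor product of $r_\bT$ with a $\bT$-module carrying the trivial Galois action.
\end{hypothesis}

These are the usual properties of a non-Eisenstein generic $\fm$. For (1) see \cite{CS17}, \cite{YZ25}. Part (2) comes from multiplicity one and the description of the cohomology (\cite{Ro90}, \cite{KSZ21}), by \cite[Prop.~5.4]{Sch18}. For $\fp=\Ker(\bT\to\co_E)$ we put $r:=r_\bT\otimes_\bT E$.

By (1) and the Hochschild-Serre spectral sequence, $H=\tH^0/p^s$ is flat over $\Lambda$, and is injective as a smooth $\Lambda$-representation of any compact subgroup of $G$. Hence $M\mapsto(H\otimes M)^{U_j}$ is exact on smooth representations of $U_j$. In particular \emph{$\cW(H)$ is divisible}.

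We recall three geometric inputs. Let $X_\infty$ be the diamond $\varprojlim_KX_{K,\bC_p}$ over $\Spa C$, formed at $v$ or at $\bar v$. Let $\bB$ be the v-sheaf $W_s(\co)/W_s(\co^+)$ on perfectoid spaces of characteristic $p$. We tacitly tensor coefficients with $\co_E$ over $\Z_p$.

\medskip\noindent\textbf{(I) Almost cohomology} (\cite{Sch13}, \cite[\S\S8, 14]{Sch17}). On an affinoid perfectoid $\Spa(R,R^+)$, the cohomology of $\bB$ is almost $W_s(R)/W_s(R^\circ)$, in degree $0$. On spatial diamonds, its almost cohomology commutes with pro-\'etale limits, and with base change from a perfectoid field to an affinoid perfectoid. It is unchanged on passing to a quasi-compact open subspace with the same rank one points. The primitive comparison theorem gives $H^i(X_\infty,\bB)=H^i(X_\infty,\Lambda)\otimes B$ almost. The same holds for the subsheaf of $\bB$ killed by a Witt vector lifting a pseudo-uniformizer. All of this reduces to the case of $\co^+/\varpi$.

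\medskip\noindent\textbf{(II) The Igusa stack} (\cite[Thm.~I]{DHKZ26}, \cite[Def.~5.4]{Kim25}). Let $S=\Spa(R,R^\circ)$ be affinoid perfectoid, and let $x:C\to R$ be a continuous homomorphism. On the Fargues-Fontaine curve over $S$, the map $a\mapsto\log[a]$ identifies $1+R^{\circ\circ}$ with $H^0(\co(1))$. The section $t_x:=\log[x(\zeta)]$ cuts out the divisor $D_x$ of the untilt defined by $x$ (\cite[\S II.2]{FS21}).

The Hodge cocharacters at $v$ and $\bar v$ are inverse to each other, and we name the two places so that the following holds at $v$. There is a v-stack $\Igs$ over $\F_p$, with a rank $3$ bundle $\cE$ on its relative curve, such that for every $x$ the space $X_x:=X_\infty\times_{\Spa C,x}S$ classifies
\begin{center}
points of $\Igs$ together with an injection $\iota:\cE\to\co^3$ whose cokernel is a line bundle on $D_x$.
\end{center}
(The level structures at the other $p$-adic places are included in $\Igs$.) The group $G$ acts through $\iota$, and the Hecke correspondences act through $\Igs$. For $\gamma\in\Omega$ we have $D_{x\gamma}=D_x$. The resulting identification $X_{x\gamma}=X_x$ is induced by the automorphism $\gamma$ of $X_\infty$, where $\varphi$ acts as the absolute Frobenius. For $\gamma=\varphi$ this is the Frobenius axiom of \cite{Kim25}.

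The cokernel of $\iota$ defines the Hodge-Tate period map $X_x\to\bP^2$. We write its coordinates as $(\ell_1:\ell_2:\ell_3)$, where $\ell_i$ is the image of the basis vector $e_i$. At $\bar v$, the period map takes values in the dual plane.

\medskip\noindent\textbf{(III) Ordinary fibres.} At either place, let $Z\subset X_\infty$ be the fibre over a $\Q_p$-point of the flag variety. Let $Q=M_Q\ltimes U_Q$ be its stabilizer in $G$, and $U_Q^\vee:=\Hom_{\Q_p}(U_Q,\Q_p)$. The ring $I$ of functions on the ordinary Igusa variety is a perfect $k$-algebra with a smooth action of $M_Q$, and has the following properties.
\begin{enumerate}
\item $Z$ contains the affinoid perfectoid attached to $I\widehat\otimes_kC$ as a $Q$-stable open subspace with the same rank one points.
\item $W_s(I)$ is the module of compactly supported sections of an $M_Q$-equivariant sheaf on $U_Q^\vee$, compatibly in $s$. An element $u\in U_Q$ acts on $W_s(I)\widehat\otimes_{W_s(k)}A$ as multiplication by $m\mapsto[\zeta^{m(u)}]$.
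\item If a compact subgroup $M_0\subset M_Q$ stabilizes a lattice $\fl\subset U_Q^\vee$, then the sections supported in $\fl$ form a subring, whose spectrum is a pro-finite \'etale $M_0$-torsor over that of its invariants.
\end{enumerate}
Property 1, and the fact that $U_Q$ acts through the formal group $\widetilde\mu_{p^\infty}\otimes U_Q$, are in \cite[\S\S4.2--4.4]{CS17}. Property 2 is the Cartier dual form of this action (\cite{Ho20}, \cite{GHH26}). The torsor in property 3 is the classical Igusa tower. These results apply here because the product of our Shimura variety with a zero-dimensional one is of PEL type \cite{RSZ20}.

\subsection{The open cell}
In the rest of \S\ref{S3} we work at $v$. Let $x,y:C\to R$ be two continuous homomorphisms to a perfectoid ring. Put $\chi_y:=y\circ\chi$ and
\[
\cW_x(R):=\cW(H)\otimes_{A,x}W_s(R^\circ),\qquad\cW_y(R):=\cW(H)\otimes_{A,y}W_s(R^\circ).
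\]
Let $\bB(\chi_y^{-1})$ be the sheaf on $X_x/U_j$ of $\chi_y$-eigensections of $\bB$ on $X_x$. By (I), Hypothesis \ref{Hglob}(1) and the flatness of $W_s(R^\circ)$ over $A$, we have an almost isomorphism
\begin{equation}\label{Ecomp}
\cW_y(R)\cong\varinjlim_jH^2\big(X_x/U_j,\bB(\chi_y^{-1})\big)_\fm.
\end{equation}
Here and below the transition maps are traces. Let $\partial_x\subset X_x$ be the locus $\ell_1=0$, and put
\[
\cD^i_x:=\varinjlim_jH^i\big(\partial_x/U_j,\bB(\chi_y^{-1})\big)_\fm.
\]
Define $\cD^i_y$ by exchanging $x$ and $y$.

Besides the semilinear action of \S\ref{S2.3}, the group $\Omega$ has an $A$-linear action on $\cW(H)$, coming from the Galois action on $H$. We denote it by $\gamma_H$, with $\varphi_H=1$.

\begin{proposition}[Exchange]\label{Pswap}
There are a $W_s(R^\circ)$-module $\cW^\circ(R)$, with commuting actions of $N$ and the Hecke operators, and equivariant maps $\alpha_x$, $\alpha_y$ with the following properties.

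(1) There are almost exact equivariant sequences
\[
\cD^1_x\to\cW^\circ(R)\xrightarrow{\alpha_y}\cW_y(R)\to\cD^2_x,\qquad
\cD^1_y\to\cW^\circ(R)\xrightarrow{\alpha_x}\cW_x(R)\to\cD^2_y.
\]

(2) Let $(R',x',y')$ be another triple and $\gamma\in\Omega$. Let $f:R\to R'$ be a continuous homomorphism with $fx=x'$ and $fy=y'\gamma$. Then there is a map $\cW^\circ(R)\to\cW^\circ(R')$ that is compatible with $\gamma\otimes f$ via $\alpha_y$, and with $\gamma_H\otimes f$ via $\alpha_x$.
\end{proposition}
\begin{proof}
Let $Y$ be the stack over $S$ classifying points of $\Igs$ together with an exact sequence
\[
0\lra\co(-1)\xrightarrow{\ i\ }\cE\xrightarrow{\ q\ }\co e_2\oplus\co e_3\lra0.
\]
On $X_x^\circ:=X_x\setminus\partial_x$, write $\iota=(\iota_1,q)$. Then $q$ is surjective, and its kernel is identified with $\co(-1)$ by the condition $\iota_1i=t_x$. Conversely, given $(i,q)$, every $\iota_1:\cE\to\co$ with $\iota_1i=t_x$ defines a point of $X^\circ_x$. Such $\iota_1$ exist locally, because $H^1(\co)$ vanishes as a v-sheaf. They form a torsor under $\Hom(\co^2,\co)=U$. Thus $X_x^\circ/U=Y$, and likewise $X_y^\circ/U=Y$.

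For $\eta\in H^0(\co(2))$, the maps $h:\cE\to\co(1)$ with $hi=\eta$ form a torsor on $Y$ under $\Hom(\co^2,\co(1))$. Let $\bB_\eta$ be the sheaf of $\bB$-valued functions $\Phi$ on this torsor such that
\[
\Phi\big(h+(\log[a],\log[b])\circ q\big)=[a]^{-1}\Phi(h).
\]
It is $N$-equivariant, since $N$ fixes $e_2$. Take $\eta=t_xt_y$. The map $\iota_1\mapsto t_y\iota_1$ identifies $\bB_\eta$ with $\bB(\chi_y^{-1})$ on $X^\circ_x/U$. By symmetry, $\bB_\eta$ is also $\bB(\chi_x^{-1})$ on $X^\circ_y/U$.

Let $H^2_c(Y,\bB_\eta)$ be the cohomology with closed quasi-compact supports. We claim that push-forward along the \'etale maps $X^\circ_x/U_j\to Y$ gives an almost isomorphism
\begin{equation}\label{Erel}
\varinjlim_jH^2\big(X_x/U_j,\partial_x/U_j;\bB(\chi_y^{-1})\big)\cong H^2_c(Y,\bB_\eta).
\end{equation}
The group $U$ acts by translations on the affine plane $\ell_1\neq0$. Let $P_j\subset X_x$ be the preimage of the closure of the polydisc of radius $p^j$. By (I), the relative cohomology at level $U_j$ is the limit over $j'\geq j$ of the cohomology with support in $P_{j'}/U_j$. So the left side is the limit of the cohomology of $X_x/U_j$ with support in $P_j/U_j$. A slightly larger polydisc is disjoint from its translates under $U\setminus U_j$. Hence a neighbourhood of $P_j/U_j$ in $X_x/U_j$ maps isomorphically onto an open subspace of $Y$. The $P_j/U_j$ are cofinal among the supports in $Y$, and the traces correspond to extension by zero. The claim follows by excision.

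Let $\cW^\circ(R)$ be $H^2_c(Y,\bB_\eta)_\fm$ tensored with the almost ideal, so that almost maps out of it are actual maps. Then (1) follows from (\ref{Ecomp}), (\ref{Erel}) and their analogues with $x$ and $y$ exchanged.

The construction is functorial in $(R,x,y)$. So for (2) it remains to see what happens when $y$ is replaced by $y\gamma$. This multiplies $t_y$ and $\eta$ by $z:=\nu(\gamma)$. Identify $(Y,\bB_\eta)$ with $(Y,\bB_{z\eta})$ by $(i,q,h)\mapsto(zi,q,h)$.
\begin{itemize}
\item On $X^\circ_y=X^\circ_{y\gamma}$ we have $h=t_x\iota_1$, so this identification lifts to the identity. By (II), the two versions of (\ref{Ecomp}) differ by the action of $\gamma$ on $H$. The absolute Frobenius acts trivially on \'etale cohomology. We obtain $\gamma_H\otimes f$.
\item On $X^\circ_x$ we have $h=t_y\iota_1=t_{y\gamma}(z^{-1}\iota_1)$, so it lifts to $t(z)^{-1}$. We obtain $(t(z)\otimes\gamma)\otimes f=\gamma\otimes f$.\qedhere
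\end{itemize}
\end{proof}

\subsection{The boundary}\label{S3.3}
Call a geometric point $\Spa(C',C'^+)\to S$ \emph{diagonal} if $y(\zeta)\in x(\zeta)^{\Q_p}$ in $C'$. This condition is symmetric in $x$ and $y$. Fix a pseudo-uniformizer $\varpi_0\in R$, and let $\bB_0\subset\bB$ be the kernel of $[\varpi_0]$. The group $U$ acts trivially on the line $\bP^1_S=\{\ell_1=0\}$. We study the fibres of $\partial_x\to\bP^1_S$.

\begin{lemma}\label{Lcell}
Let $Z$ be the fibre of $\partial_x$ at a non-diagonal geometric point with $\ell_2\neq0$. Then $M:=\varinjlim_jH^b(Z/U_j,\bB_0(\chi_y^{-1}))$ is almost zero for every $b$.
\end{lemma}
\begin{proof}
By d\'evissage and (I) we may assume that $s=1$ and $C'^+=\co_{C'}$. At this point the image of $\iota$ is $\co e_1\oplus\cE'$, where $\cE'$ is an extension of $\co e_3$ by $\co(-D_x)e_2$. By (II), the commutative group sheaf $\cG:=\Hom(\cE',\co)$ acts on $Z$, extending the action of $U$. There is an exact sequence of v-sheaves
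\[
0\lra U_{13}\lra\cG\lra1+\co^{\circ\circ}\lra0,
\]
in which $u(a,b)$ maps to $x(\zeta)^a$.

For $S'$ affinoid perfectoid over $C'$, the group $\cG(S')$ acts on the almost module $M\otimes_{\co_{C'}}\co^+(S')$, by base change. The subgroup $U$ acts through $\chi_y$. These almost modules form a v-sheaf in $S'$. Indeed, the \v Cech complexes of $\co^+$ are almost exact complexes of torsion free $\co_{C'}$-modules, so they stay almost exact after tensoring with $M$. Let $m\in M$. As $U_{13}$ acts trivially, the orbit map of $m$ descends to $1+\co^{\circ\circ}$. So on every ball $|T|\leq|c|<1$ we get an almost section $\Phi$ of $M\otimes_{\co_{C'}}\co^+$ with
\[
\Phi(1)=m,\qquad\Phi\big(x(\zeta)^a(1+T)\big)=y(\zeta)^a\,\Phi(1+T)
\]
whenever $x(\zeta)^a$ lies in the ball.

Fix $j$, and put $\xi:=x(\zeta)^{1/p^j}$. Choose $l$ with $\xi^{p^l}\equiv1\bmod\varpi_0^2$. Then choose $c$ with $|c|\geq|\xi-1|$ and $|c^{p^l}|\geq|\varpi_0|$. Multiplying by $c^{p^l}$ and discarding the terms of degree at least $p^l$ gives a linear map from the integral functions on the ball to
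\[
\co_{C'}[T^{1/p^\infty}]/(\varpi_0,T^{p^l})=\bigoplus_{e\in\Q_p/p^l\Z_p}(\co_{C'}/\varpi_0)\,(1+T)^e.
\]
It commutes with translation by $\xi$, because this translation changes $T^{p^l}$ by a multiple of $\varpi_0^2$. The image of $\Phi$ is a finite sum $\sum m_e(1+T)^e$. Up to almost zero elements, it satisfies
\[
\sum_em_e=c^{p^l}m,\qquad\big(x(\zeta)^e-y(\zeta)\big)^{1/p^j}m_e=0.
\]
Put $\Delta:=\inf_{e\in\Q_p}|x(\zeta)^e-y(\zeta)|$. It is positive, since the point is not diagonal and $|x(\zeta)^e-1|\to1$ as $|e|_p\to\infty$. So $m$ is killed by every element of absolute value less than $\Delta^{1/p^j}|c|^{p^l}$. Now let $|c|\to1$, and then $j\to\infty$.
\end{proof}

In a $W_s(R^\circ)[N]$-module, call a vector \emph{$x$-thin} if it is thin when $A$ acts through $x$.

\begin{lemma}\label{Lpoint}
Let $Z_S\subset\partial_x$ be the fibre over the section $(0:0:1)$. Then $\varinjlim_jH^b(Z_S/U_j,\bB_0(\chi_y^{-1}))$ is almost zero for $b=2$, and consists of $x$-thin vectors for $b=1$.
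\end{lemma}
\begin{proof}
Apply (III). Here $U_Q=U_{13}\times N$, and $u(\Q_p,0)$ lies in $M_Q$. The group in question is almost $H^b_c(U,M)$, where
\[
M=W_s(I)\otimes_{W_s(k),x}\big(W_s(R^\circ)/[\varpi_0]\big)(\chi_y^{-1}).
\]
The group $H^2_c(U,M)=M_U$ is a quotient of $H^1(u(\Z_p,0),M)$. This vanishes by property 3 of (III) and Galois descent.

We compute $H^\bullet_c(U_{13},M)$ on stalks over $U_Q^\vee$. If $m$ is non-zero on $U_{13}$, the stalk is killed by $x[\zeta^a]-1$ for all $a\in\Q_p$, so it is almost zero. If $m$ vanishes on $U_{13}$, then $U_{13}$ acts trivially on $M_m$. The stalk is then $0$ in degree $0$ and $M_m$ in degree $1$. Hence $H^1_c(U,M)$ is almost $H^0_c(U/U_{13},M')$, where $M'$ is the restriction of $M$ to the line $m|_{U_{13}}=0$. The group $U/U_{13}$ fixes this line pointwise. So $H^0_c(U/U_{13},M')$ satisfies the assumption of Lemma \ref{Lthin}(1).
\end{proof}

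\begin{proposition}\label{Pbdry}
(1) If $S$ has no diagonal point, then $\alpha_y$ is surjective and its kernel consists of $x$-thin vectors.

(2) In general, let $g\in W_s(R^\circ)$ be divisible by $[\varpi_0]$ in $W_s(C'^+)$ at every diagonal point. Then $g^3z$ almost lies in the image of $\alpha_y$, for every $z\in\cW_y(R)$ killed by $[\varpi_0]$.

The same holds with $x$ and $y$ exchanged.
\end{proposition}
\begin{proof}
Take the $b$-th direct image of $\bB_0(\chi_y^{-1})$ from $\partial_x/U_j$ to the \'etale site of $\bP^1_S$, and pass to the limit over $j$. Let $\cF^b$ be the extension by zero of its restriction to $\ell_2\neq0$. The Leray spectral sequences give
\[
H^a(\bP^1_S,\cF^b)\Longrightarrow\varinjlim_jH^{a+b}\big(\partial_x/U_j,Z_S/U_j;\bB_0(\chi_y^{-1})\big).
\]
By (I), the stalks of $\cF^b$ on $\ell_2\neq0$ are computed on the fibres. They are almost zero at non-diagonal points by Lemma \ref{Lcell}, and are killed by $g$ at diagonal points.

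In case (1) the abutment is almost zero. Apply Lemma \ref{Lpoint} and take the limit over $\varpi_0$. We find that $\cD_x^2$ is almost zero and that $\cD^1_x$ is $x$-thin. As $\cW_y(R)$ is divisible, (1) follows.

In case (2), $g^3$ almost kills the abutment in degree $2$. By Lemma \ref{Lpoint} it almost kills the analogue of $\cD^2_x$ with coefficients $\bB_0$. Since $z$ comes from a class with coefficients $\bB_0$, (2) follows.
\end{proof}

\section{Local-global compatibility}\label{S4}

\subsection{Frobenius descent}
Let $\mathfrak J$ be the kernel of $\bT[\Gal_{F_v}]\to\End_\bT(r_\bT)$. It kills $H$, by Hypothesis \ref{Hglob}(2).

\begin{theorem}\label{Tdesc}
The natural map $\bV(H)\otimes B\to\oW(H)$ is an isomorphism, and $\mathfrak J$ kills $\bV(H)$.
\end{theorem}
\begin{proof}
\emph{Step 1: three perfectoid rings.} View $C$ as a normed space over the trivially valued field $\F_p$. Every finite orthogonal family in $C$ extends to an orthogonal family with dense span, which we call an orthogonal basis. To see this, adjoin the elements of a countable dense set one at a time, replacing each by a shortest element of its class modulo the preceding span.

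For $\beta>0$, let $|\cdot|_\beta$ be the tensor product of the norms $|\cdot|^\beta$ and $|\cdot|$ on $C\otimes_{\F_p}C$. It is power-multiplicative, so the completion $R_\beta$ is perfectoid. Let $x$ and $y$ be the inclusions of the first and second factors. Fix a rational number $\beta_1\in(1/p,1)$ and put $\beta_2:=p\beta_1$. Let $R$ be the completion for the maximum of $|\cdot|_{\beta_1}$ and $|\cdot|_{\beta_2}$. Comparing the absolute values of $x(\varpi)$ and $y(\varpi)$, we see that $R_{\beta_1}$ and $R_{\beta_2}$ have no diagonal point. At a diagonal point of $R$ we have $x(\zeta)\in y(\zeta)^{\Z_p^\times}$.

From now on $\beta\in\{\beta_1,\beta_2\}$. Give Witt vectors the norm $\|\sum p^i[a_i]\|=\max|a_i|$, and fix an orthogonal basis $\{b\}$ of $C$. By induction on $s$, every $f\in W_s(R_\beta)$ is uniquely a convergent sum
\[
f=\sum_bx[b]\,y(\lambda_b(f)),\qquad\lambda_b(f)\in\tA,\qquad\|f\|=\max_b|b|^\beta\|\lambda_b(f)\|.
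\]
Choose $a_b\in C$ with $|a_b|=|b|^\beta$. The elements $x[b]/y[a_b]$ form an orthonormal basis of $W_s(R_\beta^\circ)$ over $y(A)$. So for a torsion $A$-module $M$, the module $M\otimes_{A,y}W_s(R^\circ_\beta)$ is a direct sum of copies of $M$.

\emph{Step 2: the exchange map.} By Proposition \ref{Pbdry}(1), both $\alpha_x$ and $\alpha_y$ are surjective over $R_\beta$, and $\Ker\alpha_x$ is $y$-thin. The components of a $y$-thin vector of $\cW_y(R_\beta)$ are thin. Hence $\alpha_y\alpha_x^{-1}$ is a well-defined $W_s(R^\circ_\beta)$-linear surjection
\[
\sigma_\beta:\cW_x(R_\beta)\lra\oW(H)\otimes_{A,y}W_s(R^\circ_\beta).
\]
It commutes with the Hecke operators. Both sides are discrete $\bT$-modules, so it is $\bT$-linear.

Let $e\in\Hom_A(\tA,\cW(H))$. Its base change along $x$ is a map $e_x:W_s(R_\beta)\to\cW_x(R_\beta)$. Define $e_{b,\beta}\in\Hom_A(\tA,\oW(H))$ by
\begin{equation}\label{Ecoef}
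e_{b,\beta}([a]w):=(1\otimes[a]\lambda_b)\,\sigma_\beta\big(e_x(y(w))\big),\qquad w\in\tA.
\end{equation}
Here $a\in C^\times$ is any element with $|a|\leq|b|^\beta$, and the definition does not depend on it.

For $\gamma\in\Gal_{\Q_p}$, the map $1\otimes\gamma$ is an automorphism of $R_\beta$. The map $1\otimes\varphi$ is an isomorphism $R_{\beta_1}\to R_{\beta_2}$. In both cases $\lambda_b\circ(1\otimes\gamma)=\gamma\circ\lambda_b$. So Proposition \ref{Pswap}(2) gives
\begin{equation}\label{Eequi}
(\gamma_He)_{b,\beta}=\gamma\circ e_{b,\beta}\circ\gamma^{-1}\quad(\gamma\in\Gal_{\Q_p}),\qquad e_{b,\beta_2}=\varphi\circ e_{b,\beta_1}\circ\varphi^{-1}.
\end{equation}

\emph{Step 3: crossing the diagonal.} We show that $e_{b,\beta_1}=e_{b,\beta_2}$. Fix $w\in\tA$, and let $z:=e_x(y(w))\in\cW_x(R)$. It is killed by $[\varpi_0]$, where $\varpi_0=y(\varpi)^l$ for some $l$. Let $\mathcal S$ be a finite subset of the basis, containing $b$, such that $\sigma_{\beta_1}(z)$ and $\sigma_{\beta_2}(z)$ have no components outside $\mathcal S$. For integers $d$ and $j$, put
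\[
g_0:=\prod_{i=0}^{p^d-1}\Big(x[\varpi^{1/p^j}]-y[(\zeta^i-1)^{1/p^j}]\Big),\qquad g:=x[\varpi^{1/p^j}]\,g_0^{3s}.
\]
Then $g$ is a polynomial in $x[\varpi^{1/p^j}]$ with coefficients in $y(A)$. Its leading term is $x[\varpi^\delta]$, where $\delta\leq(3s+1)p^{d-j}$.

First fix $j-d$ so large that $(3s+1)p^{d-j}$ is less than $1$, and less than every non-zero distance between valuations of elements of $\mathcal S$. Then take $d$ so large that $dp^{d-j}/2>l$. By Lemma \ref{Lcap}, $g_0$ lies in $(p,[\varpi_0])$ at every diagonal point, so $g_0^s$ is divisible by $[\varpi_0]$ there. By Proposition \ref{Pbdry}(2), $gz$ lifts to $\cW^\circ(R)$. Applying $\alpha_y$ to a lift, we conclude:
\begin{equation}\label{Eglue}
g\sigma_{\beta_1}(z)\text{ and }g\sigma_{\beta_2}(z)\text{ come from the same element of }\oW(H)\otimes_{A,y}W_s(R^\circ).
\end{equation}

By the choice of $j-d$, the elements $\varpi^cb'$, for $b'\in\mathcal S$ and $c\in p^{-j}\Z\cap[0,\delta]$, are orthogonal. Extend them to a second orthogonal basis, and let $\lambda'$ be the coefficient of $\varpi^\delta b$ for that basis. As $g$ is monic,
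\[
\lambda'(g\cdot x[b'])=\lambda_b(x[b'])\qquad\text{for all }b'\in\mathcal S.
\]
Take $a\in C^\times$ with $|a|\leq|\varpi b|^{\beta_i}$ for $i=1,2$. Then $[a]\lambda'$ maps both $W_s(R^\circ_{\beta_i})$ to $A$, and the two maps agree on $W_s(R^\circ)$. Apply $1\otimes[a]\lambda'$ to (\ref{Eglue}). By (\ref{Ecoef}) we get $e_{b,\beta_1}([a]w)=e_{b,\beta_2}([a]w)$. Since $a$ does not depend on $w$, the claim follows.

\emph{Step 4: conclusion.} Write $e_b$ for the common value. By (\ref{Eequi}) it commutes with $\varphi$. Its kernel contains a power of $[\varpi]$ and is stable under $\varphi^{-1}$. So $e_b(1)$ is almost zero, hence zero. Thus $e_b\in\bV(H)$.

By (\ref{Eequi}) again, $e\mapsto e_b$ is $\bT[\Gal_{\Q_p}]$-linear, where the action on $e$ is through $H$. So $\mathfrak J$ kills the $\Lambda$-span $M\subset\bV(H)$ of all the $e_b$. Since $\cW(H)$ is divisible, the elements $e_x(y(w))$ generate $\cW_x(R_\beta)$. Since $\sigma_\beta$ is surjective, so is $M\otimes B\to\oW(H)$. By Lemma \ref{Lphi} this map is an isomorphism, and $M=\bV(H)$.
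\end{proof}

\subsection{Locally algebraic vectors}
We now work at $\bar v$. We use the following form of Faltings's Hodge-Tate decomposition. It follows from Kostant's theorem and the computation of the geometric Sen operator in \cite{RC22}.

\medskip\noindent\textbf{(IV)} Let $\cL$ be the local system on $X_K$ attached to an irreducible algebraic representation $L^\vee$ of $G$. For $q=0,1,2$, the $q$-th direct image of $\cL\otimes\widehat\co$ from the pro-\'etale site to the \'etale site of $X_{K,\bC_p}$ is $\cE_q(k_q)$. Here $\cE_q$ is a vector bundle defined over $\Q_p$, and the integers $k_0,k_1,k_2$ are distinct. For trivial $L$ these sheaves are $\Omega^q(-q)$ \cite{Sch13}.

\medskip So the Hodge-Tate weights of $H^2(X_K,\cL)$ are among the $k_q$, and $k_2$ does not occur in the kernel of the edge map $H^2(X_K,\cL)\to H^0(X_{K,\bC_p},\cE_2(k_2))$.

\begin{proposition}\label{Pnonv}
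Let $\Pi$ be as in Theorem \ref{Tmain}. There are $c\geq0$ and a $U_{-c}$-invariant $f\in\Pi^0$ with the following property. Put $\mu:=[\zeta^{p^c}]-1$, so that $f\otimes\mu^{-1}\in H_s\otimes B$ is a $\chi$-eigenvector for $U_{-c}$. Then the order of its class in $\oW(H_s)$ tends to infinity with $s$.
\end{proposition}
\begin{proof}
A vector $e\in\pi^K$ defines a class $c_e\in\Hom_K(L,\tH)=H^2(X_K,\cL)_\fm$. If $e\neq0$, the representation of $\Gal_F$ generated by $c_e$ is $r$-isotypic, so it has the weight $k_2$ at $\bar v$. Replacing $\Pi$ by a translate under $\Gal_F$ does not affect the statement. So we may assume that the edge map is non-zero on some $c_e$. It is $G$-equivariant and $\pi$ is irreducible, so it is then non-zero on $c_e$ for every $e\neq0$.

\emph{Step 1: Fourier coefficients.} Apply (III) to the point of the dual plane whose stabilizer $Q$ has $U_Q=U$. Now $N\subset M_Q=\GL_1\times\GL_2$. Put $\cI:=W(I)\widehat\otimes_{W(k)}\co_{\bC_p}$. For $m\in U^\vee$, let $\cI_m$ be its $p$-adically completed stalk. The group $U$ acts on $\cI_m$ by the smooth character $\psi_m(u)=\theta([\zeta^{m(u)}])$, where $\theta$ is Fontaine's map.

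For a compact open $U'\subset U$, orient $\wedge^2U'$ by a $p$-power multiple of the standard generator. This identifies $H^2(U',-)$ with the coinvariants. Corestriction becomes the natural projection, and restriction becomes the transfer.

Let $f\in\pi\otimes_EL^U$, and choose $U'\subset\Ker\psi_m$ fixing $f$. Then $f$ defines a class in the degree $2$ cohomology of $X_\infty/U'$. Restrict it to $Z/U'$, with coefficients in $\widehat\co$. We get an element of $\cI[1/p]_{U'}$. Let $\Phi_m(f)\in\cI_m[1/p]$ be its image, multiplied by the volume of $U'$. This does not depend on $U'$. We have $\Phi_m(uf)=\psi_m(u)\Phi_m(f)$ for $u\in U$. For $g\in M_Q$, the element $\Phi_{gm}(gf)$ equals $g\Phi_m(f)$ up to a non-zero scalar, which is $1$ if $g\in N$.

\emph{Step 2: if $\Phi_m(e\otimes l)=0$ for all $m\in U^\vee$ and $l\in L^U$, then $e=0$.} Let $K$ be a principal congruence subgroup fixing $e$, and put $U':=K\cap U$. Let $\fl$ be the lattice of those $m$ for which $\psi_m$ is trivial on $U'$, and let $\cI_\fl$ be the corresponding summand of $\cI$. The complementary summand splits into two parts. On each part tensored with $L^\vee$, the operator $u-1$ is invertible for one of the two generators $u$ of $U'$. Therefore
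\[
H^2(Z/U',\cL\otimes\widehat\co)=(L^\vee\otimes_{\Z_p}\cI)_{U'}=(L^U)^\vee\otimes_{\Z_p}\cI_\fl.
\]
As $\cI_\fl$ embeds in the product of its completed stalks, $c_e$ vanishes in this group.

By property 3 of (III), the cohomology complex of $Z/U'$ is obtained from that of $Z/(K\cap Q)$ by completed base change along $\cI_\fl^{K\cap M_Q}\to\cI_\fl$. This ring map is a completed union of a sequence of finite \'etale covers, so it has a linear retraction. Hence $c_e$ already vanishes on $Z/(K\cap Q)\subset X_{K,\bC_p}$.

This subspace contains a non-empty open subset of every connected component of $X_{K,\bC_p}$. Indeed, the ordinary locus is open and meets every component. Its preimage in $X_\infty$ is $G$-stable and lies over the $\Q_p$-points of the flag variety. The group $\mathrm{SL}_3(\Q_p)$ is transitive on these points and acts trivially on $\pi_0(X_\infty)$. It follows that the section of $\cE_2$ attached to $c_e$ is zero, and so $e=0$.

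\emph{Step 3: genericity.} Let $m_0$ be the form $u(a,b)\mapsto a$. We claim that $\Phi_{m_0}(f)$ is not $N$-invariant for some $f$. Suppose otherwise. As $\pi$ is smooth and $L$ is algebraic, each map $e\mapsto\Phi_{m_0}(e\otimes l)$ then factors through the coinvariants of $\pi$ for the degenerate character $\psi_{m_0}\otimes1$ of $UN$.

Since $\pi$ is generic, the bottom step of its Bernstein-Zelevinsky filtration is non-zero \cite[\S3]{BZ77}. This step is $Q$-stable, and maps to zero both in these coinvariants and in $\pi_U$. As $M_Q$ is transitive on $U^\vee\setminus\{0\}$, all the $\Phi_m$ vanish on its tensor product with $L^U$. This contradicts Step 2.

\emph{Step 4: reduction modulo $p^s$.} Take $f$ as in Step 3, scaled to lie in $\Pi^0$. Take $c\geq0$ such that $U_{-c}$ fixes $f$, and $n\in N$ with $(n-1)\Phi_{m_0}(f)\neq0$. Let $M$ be the stalk of $W_s(I)$ at $m_0$, a smooth representation of $N$.

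Formula (\ref{Ecomp}) also holds at $\bar v$, with $R=C$ and $x=y=\mathrm{id}$. Restricting to $Z$ and taking the stalk at $m_0$ gives an $N$-equivariant almost map
\[
\kappa:\cW(H_s)\lra H^2_c\big(U,W_s(I)\otimes_{W_s(k)}B(\chi^{-1})\big)\lra M\otimes_{W_s(k)}B.
\]
The class of $f\otimes\mu^{-1}$ has coefficients in the subsheaf $\bB[\mu]\cong W_s(\co^+)/\mu$. So $\kappa(f\otimes\mu^{-1})$ comes from an almost element of the submodule $M\otimes_{W_s(k)}A/\mu$. We have $\theta(\mu)=0$. By functoriality in the coefficients, $\theta$ sends this element to the reduction modulo $p^s$ of $\Phi_{m_0}(f)/\mathrm{vol}(U_{-c})$.

Suppose that $p^a(f\otimes\mu^{-1})$ is thin. By Lemma \ref{Lthin}(2), its image under $\kappa$ is fixed by $n$. Hence $p^{a+1}(n-1)\Phi_{m_0}(f)/\mathrm{vol}(U_{-c})$ lies in $p^s\cI_{m_0}$. This bounds $s-a$ independently of $s$.
\end{proof}

\subsection{Invariant norms and Galois representations}
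\begin{proof}[Proof of Theorem \ref{Tmain}]
(1) Let $\mathfrak k$ be the kernel of $E[\Gal_{\Q_p}]\to\End_E(\rho)$, a maximal two-sided ideal. Put $\mathcal A:=\bT[\Gal_{F_v}]/\mathfrak J\subset\End_\bT(r_\bT)$. Since $\rho$ is absolutely irreducible, Burnside's theorem and Nakayama's lemma show that this inclusion becomes an equality after localizing at $\fp$. So $(\mathcal A/\fp\mathcal A)[1/p]=\End_E(\rho)$. Thus every element of $\mathfrak k$ has a $p$-power multiple in $\co_E[\Gal_{\Q_p}]$ that maps to zero in $\mathcal A/\fp\mathcal A$.

We have injections $\Pi^0/p^s\hookrightarrow\tH^0[\fp]/p^s\hookrightarrow H_s$, and $\bV$ preserves them. By Theorem \ref{Tdesc}, the values of $\bV$ on the first two terms are $\mathcal A/\fp\mathcal A$-modules, for every $s$. Hence
\begin{equation}\label{Eann}
\mathfrak k\subset\fa(\tH^0[\fp])\subset\fa(\Pi^0).
\end{equation}
Moreover, $\oW(\Pi^0/p^s)$ is a $\varphi^{\pm1}$-stable submodule of $\oW(H_s)=\bV(H_s)\otimes B$. By Lemma \ref{Lphi},
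\begin{equation}\label{Econst}
\oW(\Pi^0/p^s)=\bV(\Pi^0/p^s)\otimes B.
\end{equation}
By Proposition \ref{Pnonv}, no power of $p$ kills these modules for all $s$. So $\fa(\Pi^0)$ is a proper ideal, and it equals $\mathfrak k$. Then $\rho$ is the unique simple module over $E[\Gal_{\Q_p}]/\fa(\Pi^0)$. By \S\ref{S2.3} this algebra depends only on the equivalence class of the norm.

(2) After scaling, the given map $\jmath$ sends $\Pi^0$ into $\tH'^0[\fp']$. It is injective, so Proposition \ref{Pnonv} applies to $\jmath(\Pi)\subset\tH'[\fp']$. Multiplying the resulting vector by a power of $p$, we may assume that it lies in $\jmath(\Pi^0)$. By (\ref{Econst}), the images of the maps
\[
\bV(\Pi^0/p^s)\lra\bV(\tH'^0[\fp']/p^s)
\]
are therefore not all killed by one power of $p$.

Suppose that $\rho\not\cong\rho'$, and let $\mathfrak k'$ be the ideal attached to $\rho'$. Then $1\in\mathfrak k+\mathfrak k'$. By (\ref{Eann}), some power of $p$ is the sum of an element that kills all the sources and an element that kills all the targets. This power of $p$ kills all the images, a contradiction.
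\end{proof}

\begin{thebibliography}{DHKZ26}
\bibitem[BB10]{BB10} L.~Berger, C.~Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).
\bibitem[BZ77]{BZ77} I.~Bernstein, A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'ENS 10 (1977).
\bibitem[Br04]{Br04} C.~Breuil, \emph{Invariant $\mathcal L$ et s\'erie sp\'eciale $p$-adique}, Ann. Sci. \'ENS 37 (2004).
\bibitem[Br15]{Br15} C.~Breuil, \emph{Induction parabolique et $(\varphi,\Gamma)$-modules}, Algebra Number Theory 9 (2015).
\bibitem[BD20]{BD20} C.~Breuil, Y.~Ding, \emph{Higher $\mathcal L$-invariants for $\GL_3(\Q_p)$ and local-global compatibility}, Cambridge J. Math. 8 (2020).
\bibitem[BHH$^+$26]{BHH26} C.~Breuil, F.~Herzig, Y.~Hu, K.~Koziol, S.~Morra, B.~Schraen, S.~W.~Shin, \emph{To be or not to be local}, arXiv:2606.28818.
\bibitem[BS07]{BS07} C.~Breuil, P.~Schneider, \emph{First steps towards $p$-adic Langlands functoriality}, J. reine angew. Math. 610 (2007).
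\bibitem[CS17]{CS17} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Col10]{Col10} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[DHKZ26]{DHKZ26} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Di24]{Di24} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_3(\Q_p)$}, arXiv preprint (2024).
\bibitem[Di25]{Di25} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_n$}, arXiv:2407.21237.
\bibitem[Dr83]{Dr83} V.~Drinfeld, \emph{Two-dimensional $l$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).
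\bibitem[Em11]{Em11} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011).
\bibitem[FS21]{FS21} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GHH26]{GHH26} A.~Graham, P.~van Hoften, S.~Howe, \emph{$p$-adic Maass-Shimura operators on $\mu$-ordinary Igusa varieties}, arXiv:2607.07427.
\bibitem[He26a]{He26a} Y.~He, \emph{Toward the $p$-adic Hodge parameters in the potentially crystalline representations of $\GL_n$}, arXiv:2602.21063.
\bibitem[He26b]{He26b} Y.~He, \emph{Towards the $p$-adic Hodge parameters in semistable representations of $\GL_n(\Q_p)$}, arXiv:2604.01846.
\bibitem[Ho20]{Ho20} S.~Howe, \emph{A unipotent circle action on $p$-adic modular forms}, arXiv:2003.11129.
\bibitem[Ho25]{Ho25} S.~Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.
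\bibitem[Kim25]{Kim25} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[KSZ21]{KSZ21} M.~Kisin, S.~W.~Shin, Y.~Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.
\bibitem[Liu21]{Liu21} K.~Liu, \emph{Local-global compatibility of mod $p$ Langlands program for certain Shimura varieties}, arXiv:2106.10674.
\bibitem[RSZ20]{RSZ20} M.~Rapoport, B.~Smithling, W.~Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).
\bibitem[RC22]{RC22} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Ro90]{Ro90} J.~Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123 (1990).
\bibitem[ST06]{ST06} P.~Schneider, J.~Teitelbaum, \emph{Banach-Hecke algebras and $p$-adic Galois representations}, Doc. Math., Extra Vol. (2006).
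\bibitem[Sch13]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Sch18]{Sch18} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem[YZ25]{YZ25} X.~Yang, X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv preprint (2025).
\end{thebibliography}
\end{document}
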